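\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\fqbar}{\overline{\mathbb{F}}_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Prob}{Prob}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[Hypersurfaces without the large $q$ limit]{Random matrix statistics for smooth hypersurfaces without the large $q$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

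\begin{document}

\begin{abstract}
Let $X$ be a random smooth hypersurface of dimension $n\geq 1$ and degree $d\geq 3$ over $\fq$. Let $q$, $n$ and $d$ vary in any way such that the middle Betti number tends to infinity. We show that the traces of powers of the unitarized Frobenius of $X$ have the same limiting joint moments as those of a Haar random orthogonal or symplectic matrix if and only if $q^n\to\infty$. In particular, these random matrix statistics hold exactly over any fixed finite field as the dimension grows, already for cubics over $\mathbb{F}_2$. For plane curves, this removes the hypothesis $d>q^{1+\varepsilon}$ from the central limit theorem of Bucur, David, Feigon and Lal\'in. Under the same condition, the $L$-function of $X$ converges in law, on the whole half-plane to the right of the critical line, to the exponential of a Gaussian analytic function. The proofs establish asymptotic independence of the local conditions at closed points, even in fixed degree, by counting subspaces of finite algebras that are isotropic for a cubic form.
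\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine exactly when the traces of Frobenius on a random smooth hypersurface over a finite field follow random matrix statistics (Theorem \ref{main.traces}). We then find the limiting distribution of its $L$-function (Theorem \ref{main.L}).

Katz and Sarnak \cite{KS} proved that the zeroes of zeta functions of curves and hypersurfaces are distributed like eigenvalues of large random matrices. They use Deligne's equidistribution theorem \cite{WeilII}, so the size $q$ of the field must go to infinity before the Betti number does. It is a long-standing problem to decide what survives without this order of limits, and especially for fixed $q$. For curves, the question is recorded in \cite[``Fixed $q$'']{AIM}.

For the trace of Frobenius on hyperelliptic curves, Kurlberg and Rudnick \cite{KR} gave a complete answer. The limit is Gaussian when $q$ and the genus both grow, at any rates, and it is not Gaussian when $q$ is fixed. For smooth hypersurfaces the known results are partial. They rest on Poonen's sieve \cite{Poonen}, in which the dimension is fixed and the degree $d$ goes to infinity. Bucur, David, Feigon and Lal\'in \cite{BDFL} found the law of the number of points on a smooth plane curve for fixed $q$, and obtained a Gaussian limit when $q\to\infty$ and $d>q^{1+\varepsilon}$; see \cite{BK} for complete intersections. Howe \cite[Theorem C]{Howe} computed the limiting averages of all symmetric functions of the Frobenius eigenvalues for fixed $q$ and fixed dimension. They are given by an Euler product, and match the random matrix averages only up to $O(q^{-1/2})$. Kurlberg and Wigman \cite{KW} constructed special families of curves over a fixed field whose point counts become Gaussian after recentring and rescaling.

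We settle the problem for the traces of powers of Frobenius in the universal families of smooth hypersurfaces, allowing all three parameters to vary.

\subsection{Traces of Frobenius}
Let $n\geq1$ and $d\geq3$. Choose $F$ uniformly among the forms of degree $d$ in $n+2$ variables over $\fq$ that define a smooth hypersurface $X\subseteq\PP^{n+1}$. The primitive middle cohomology of $X$ has dimension
\[ N=\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}, \]
so $N\to\infty$ if and only if $n+d\to\infty$. By \cite{WeilI}, the eigenvalues of $q^{-n/2}$ times Frobenius on this space are those of an element $\Theta$ of the compact group $G$, where $G=O(N)$ for $n$ even and $G=USp(N)$ for $n$ odd. The trace formula reads
\begin{equation}\label{eq.trace}
(-1)^n\Tr\Theta^k=q^{-nk/2}\left(\#X(\mathbb{F}_{q^k})-\#\PP^n(\mathbb{F}_{q^k})\right).
\end{equation}

Let $\gamma_1,\gamma_2,\ldots$ be independent standard real Gaussians. Let $\eta_k=1$ for $k$ even and $\eta_k=0$ for $k$ odd.

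\begin{maintheorem}\label{main.traces}
Let $(q,n,d)$ run through any sequence with $n\geq1$, $d\geq3$ and $n+d\to\infty$. The following are equivalent.
\begin{enumerate}
\item $q^n\to\infty$.
\item All joint moments of the random variables $(-1)^n\Tr\Theta^k$, $k\geq1$, converge to those of $\sqrt{k}\,\gamma_k+\eta_k$, $k\geq1$.
\item For every symmetric function $f$, evaluated on eigenvalues,
\[ \E[f(\Theta)]-\int_G f(g)\,dg\longrightarrow0. \]
\end{enumerate}
\end{maintheorem}

Diaconis and Shahshahani \cite{DS} showed that (2) holds for a Haar random element of $G$ as $N\to\infty$. Thus (2) and (3) are equivalent, and what we prove is the equivalence with (1).

\begin{example}
Fix $q$ and $d\geq 3$ and let $n\to\infty$. Then the limit is exactly the random matrix limit, with no arithmetic correction. For instance, for a random smooth cubic $n$-fold over $\mathbb{F}_2$,
\[ \left(\frac{\#X(\mathbb{F}_2)-\#\PP^n(\mathbb{F}_2)}{2^{n/2}},\ \frac{\#X(\mathbb{F}_4)-\#\PP^n(\mathbb{F}_4)}{2^{n}}\right)\longrightarrow(\gamma_1,\ \sqrt2\,\gamma_2+1) \]
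in law. Using the description of the Haar averages in \cite[Theorem A]{Howe}, the full statement is that, coefficient by coefficient,
\[ \E\Big[\prod_i\frac{1}{\det(1-z_i\Theta)}\Big]\longrightarrow
\begin{cases}\prod_{i\leq j}(1-z_iz_j)^{-1}&\text{along even }n,\\ \prod_{i<j}(1-z_iz_j)^{-1}&\text{along odd }n.\end{cases} \]
\end{example}

\begin{example}
For smooth plane curves, $(\#X(\fq)-q-1)/\sqrt q$ tends to a standard Gaussian whenever $q$ and $d$ both tend to infinity. This is \cite[Corollary 1.4]{BDFL} without the hypothesis $d>q^{1+\varepsilon}$.
\end{example}

\begin{remark}
The closest earlier result that we know in fixed degree is due to Dalzell, Harrow, Koh and La Placa \cite{DHKL}. They show that the normalized number of zeroes of a random cubic polynomial on $\mathbb{F}_2^m$ has Gaussian moments in the limit. This is the analogue of the case $q=2$, $d=3$, $k=1$, with no smoothness condition.
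\end{remark}

\subsection{$L$-functions}
Put $L(z)=\det(1-z\Theta)$. Under the substitution $z=q^{n/2-s}$, the open unit disc corresponds to the half-plane to the right of the critical line.

\begin{maintheorem}\label{main.L}
Consider a sequence as in Theorem \ref{main.traces} with $q^n\to\infty$ and with $n$ of constant parity. Then
\[ L(z)\longrightarrow(1-z^2)^{(-1)^n/2}\exp\Big(\sum_{k\geq1}\frac{\gamma_k}{\sqrt k}z^k\Big) \]
in law, in the space of holomorphic functions on $|z|<1$ with the topology of locally uniform convergence.
\end{maintheorem}

In particular, $\log L$ is bounded in probability on every compact subset of the disc. The Riemann hypothesis gives only the bound $O(N)$, and $N$ is exponential in $n$. For this reason Theorem \ref{main.L} does not follow from Theorem \ref{main.traces}: in fixed degree, we have to control $\Tr\Theta^k$ for $k$ beyond every fixed multiple of $n$. We reach $k=n^{5/4}$ in Proposition \ref{prop.variance}.

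\begin{remark}
These theorems do not address the spacings between consecutive eigenvalues, which depend on $\Tr\Theta^k$ for $k$ comparable to $N$. We make no claim about the spacing laws of \cite{KS} for fixed $q$.
\end{remark}

\subsection{The method}
As in \cite{BDFL,Howe}, we write the statistics of $X$ in terms of random variables attached to the closed points of projective space, and show that these are asymptotically independent. When $d\to\infty$, any fixed set of points eventually imposes independent conditions on forms of degree $d$. In fixed degree this fails, so we count the dependent configurations instead.

A dependence is a subspace $U$ of a finite $\fq$-algebra $R$ together with a linear form on $R$ that kills all products of three elements of $U$. For a finite field $K$, the algebra $K\times K$ governs the variance of the number of $K$-points. The algebra $K[\epsilon]/(\epsilon^2)$ governs the singular $K$-points. A single estimate, Proposition \ref{prop.isotropic}, treats both.

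Singular points of very large degree need another argument, because Poonen's decoupling by $p$th powers requires $d$ to be large compared with the characteristic $p$. We locate these points using the ranks of Frobenius twists of the matrix of first order jets.

\subsection{Organization}
Section \ref{s.products} counts isotropic subspaces. Section \ref{s.sieve} shows that singular points of large degree are rare, uniformly in the parameters. We prove Theorem \ref{main.traces} in Section \ref{s.moments} and Theorem \ref{main.L} in Section \ref{s.L}.

From Section \ref{s.sieve} on, $m=n+2$, and $F$ is uniform among \emph{all} forms of degree $d$ in $m$ variables over $\fq$ unless we say otherwise. Implied constants never depend on $q$, $n$ or $d$. Since $q\geq2$, we often absorb a factor $e^{O(A)}$ into $q^{O(A)}$.

\section{Products of subspaces}\label{s.products}

In this section we show that almost all tuples that are isotropic for a cubic form $\varphi(u^3)$ on a finite algebra come from subalgebras. The main result is Proposition \ref{prop.isotropic}.

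\subsection{Two lemmas}
Let $R$ be a finite-dimensional commutative $\fq$-algebra with at most two maximal ideals. Subalgebras contain $1$. For subspaces $U,V\subseteq R$, we write $UV$ for the span of the products $uv$. We call a subspace \emph{regular} if all of its nonzero elements are units.

Suppose that a subalgebra $R'$ contains a regular subspace $A$. Then
\begin{equation}\label{eq.module}
\text{every nonzero $R'$-module has dimension at least }\dim A.
\end{equation}
Indeed, the nonzero elements of $A$ have finite multiplicative order, so they are units of $R'$. Hence $a\mapsto av$ is injective on $A$ for each $v\neq0$.

The following is a variant of the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}; see also \cite{BL,MZ}. The proof uses the linear form of Dyson's transform, as in \cite{HLX}.

\begin{lemma}\label{lemma.kneser}
Let $U\subseteq R$ be a subspace containing $1$ and a regular subspace $A$ of dimension $s\geq2$. Put $B=\{b\in R: bU\subseteq U^2\}$, so that $U\subseteq B\subseteq U^2$. Then either $U^2$ is a subalgebra or $\dim B\leq\dim U^2-s/2$.
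\end{lemma}
\begin{proof}
Let $e=\dim U^2-\dim B$, and suppose $e<s/2$. Consider the pairs of subspaces $(U',V)$ such that
\[ 1\in U'\subseteq U,\quad B\subseteq V,\quad U'V\subseteq U^2,\quad \dim U'+\dim V=\dim U+\dim B. \]
One such pair is $(U,B)$. Choose one with $V$ maximal. If $v\in V$ is a unit, then $(U'\cap v^{-1}V,\,V+vU')$ is another such pair, so $vU'\subseteq V$.

The space $V$ is spanned by its units. Indeed, for $v\in V$, each maximal ideal contains at most one element of $v+A$, while $\#A\geq4$. Thus $V$ is a module over the subalgebra $R'$ generated by $U'$. Since $V\subseteq U^2$, the codimension of $U'$ in $U$ is at most $e$. So $R'$ contains the regular subspace $A\cap U'$, which has dimension at least $s-e>e$.

Let $u\in U$. Since $uB\subseteq U^2$, the $R'$-module $(V+uV)/V$ has dimension at most $\dim(U^2/V)+\dim(V/B)=e$. It is zero by \eqref{eq.module}. Hence $UV\subseteq V$. As $1\in V\subseteq U^2$, it follows that $U^2$ is the subalgebra generated by $U$.
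\end{proof}

\begin{lemma}\label{lemma.ratio}
Let $U\subseteq R$ be a subspace, let $A\subseteq U$ be regular, and let $u\in R$. If $\dim(U+\fq u)^2-\dim U^2<\dim A$, then $u=b/a$ for some $b\in U^2$ and some nonzero $a\in A$.
\end{lemma}
\begin{proof}
The map $a\mapsto au$ from $A$ to $(U+\fq u)^2/U^2$ has a nonzero kernel.
\end{proof}

\subsection{Isotropic tuples}
Let $D=\dim R$. Let $\varphi:R\to\fq$ be a linear form such that the pairing $\varphi(ab)$ is nondegenerate. We call a subalgebra \emph{Lagrangian} if it equals its own orthogonal complement. Equivalently, it has dimension $D/2$ and $\varphi$ vanishes on it.

\begin{proposition}\label{prop.isotropic}
Let $s$ and $m$ be integers with $\max(2,\sqrt D)\leq s\leq m/10$. Consider the tuples $(u_1,\ldots,u_m)\in R^m$, with span $U$, such that
\begin{enumerate}
\item $u_1=1$, and $u_1,\ldots,u_s$ is a basis of a regular subspace,
\item $\varphi(U^3)=0$, and
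\item $U$ is not contained in a Lagrangian subalgebra.
\end{enumerate}
Their number is at most $q^{mD/2-sm/8+O(D^{3/2}+m)}$, with an absolute implied constant.
\end{proposition}
\begin{proof}
Let $U_j$ be the span of $u_1,\ldots,u_j$, and put $h_j=\dim U_j^2$ and $i_j=h_j-h_{j-1}$. There are at most $2^{m+D}$ possible sequences $(h_j)$, so we may fix one. For $j\geq2$, let $q^{c_j}$ be the largest number of values that $u_j$ takes among our tuples with given $u_1,\ldots,u_{j-1}$. We must bound $\sum c_j$.

Since $u_j$ is orthogonal to $U_{j-1}^2$, we always have
\begin{equation}\label{eq.upper}
c_j\leq D-h_{j-1}.
\end{equation}
Let $\sigma=\lceil\sqrt D\rceil\leq s$. Call $j$ \emph{ordinary} if $j>\sigma$ and $i_j<\sigma$. At most $2\sigma$ indices are not ordinary. For ordinary $j$, Lemma \ref{lemma.ratio} with $A=U_{i_j+1}$ gives
\begin{equation}\label{eq.lower}
c_j\leq h_j+1.
\end{equation}
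Averaging the two bounds gives $c_j\leq D/2+(i_j+1)/2$ for ordinary $j$. Therefore
\[ \sum_j\max(c_j-D/2,\,0)=O(D^{3/2}+m). \]
It remains to show that $c_j\leq D/2-s/4$ for at least $m/2$ indices. Let $j>s$ be ordinary.

Suppose first that $i_j=0$, so that $u_jU_{j-1}\subseteq U_{j-1}^2$. If $U_{j-1}^2$ is not a subalgebra, then Lemma \ref{lemma.kneser} gives $c_j\leq h_{j-1}-s/2$, and we average this with \eqref{eq.upper}. If $R'=U_{j-1}^2$ is a subalgebra, then $R'^\perp$ contains both $R'$ and $U$, so $R'^\perp\neq R'$ by (3). Applying \eqref{eq.module} to $R'^\perp/R'$ gives $D-2h_{j-1}\geq s$. Since $u_j\in R'$, we get $c_j\leq h_{j-1}\leq D/2-s/2$.

Suppose next that $i_j>0$. By \eqref{eq.upper} and \eqref{eq.lower}, the desired bound holds unless $h_{j-1}<D/2+s/4$ and $h_j>D/2-s/4-1$. For all such $j$ but the first, the numbers $h_{j-1}$ are distinct integers in an interval of length $s/2+1$. So there are at most $s/2+3$ exceptions.

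The bound thus holds for at least $m-s-2\sigma-s/2-3$ indices. This is at least $m/2$ because $\sigma\leq s\leq m/10$ and $m\geq20$.
\end{proof}

\section{Singular points of large degree}\label{s.sieve}

In this section we prove the tail estimate that lets us pass from all forms to smooth ones, Proposition \ref{prop.tail}. We prepare two tools in \S\ref{ss.twists} and \S\ref{ss.cutting}, and give the proof in \S\ref{ss.tail-proof}.

\subsection{Setup}
We say that $F$ is singular at a point if $F$ and its first derivatives vanish there.

\begin{proposition}\label{prop.tail}
For $\kappa\geq1$, the probability that $F$ is singular at some closed point of $\PP^{m-1}$ of degree greater than $\kappa$ is $O(2^{-\kappa})+o(1)$. Here $o(1)$ tends to $0$ as $m+d\to\infty$, uniformly in $q$.
\end{proposition}

We will use three elementary facts.
\begin{enumerate}
\item[(F1)] Over $\fqbar$, a form of degree $d\geq2l-1$ can be prescribed to first order at any $l$ distinct points. To isolate one point, multiply by squares of linear forms through the others.
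\item[(F2)] Over $\fqbar$, a form of degree $d\geq3$ can be prescribed to first order at any linearly independent points. Indeed, the jet at the $i$th coordinate point consists of the coefficients of the $x_i^{d-1}x_j$, and these monomials are distinct for distinct $(i,j)$.
\item[(F3)] Let $\Lambda\subseteq\fq^m$ be a subspace of dimension $r$, cut out by coordinates $y_1,\ldots,y_{m-r}$. Write $F\equiv F_0+\sum_a y_aF_a$ modulo $(y_1,\ldots,y_{m-r})^2$. Then $F_0$ and the $F_a$ are independent uniform forms on $\Lambda$, of degrees $d$ and $d-1$. The form $F$ is singular at $x\in\PP(\Lambda)$ if and only if $F_0$ is singular at $x$ and every $F_a$, $a\geq 1$, vanishes at $x$.
\end{enumerate}

\subsection{Frobenius twists of jets}\label{ss.twists}
We work on $\Aff^{m-1}$ with coordinates $x_2,\ldots,x_m$, and all subvarieties are over $\fqbar$. Let $S$ be an $M$-dimensional space of polynomials over $\fq$ of degree at most $d$. For $f\in S$, let $\Sing f$ be the common zero set of $f,\partial_2f,\ldots,\partial_mf$.

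Let $J$ be the $m\times M$ matrix whose columns are $(f,\partial_2f,\ldots,\partial_mf)$, for $f$ in a basis of $S$. Let $J^{(q^i)}$ be obtained by raising each entry to the power $q^i$. Let $J_l$ be the $lm\times M$ matrix obtained by stacking $J^{(q^i)}$ for $0\leq i<l$. For an irreducible subvariety $W$, possibly a point, let $\rho_l(W)$ be the rank of $J_l$ over the function field of $W$. These ranks can only drop on passing to a subvariety.

The increment $\delta_l=\rho_l-\rho_{l-1}$ is the rank of the rows of $J$ modulo those of $J_{l-1}^{(q)}$. Hence $m\geq\delta_1\geq\delta_2\geq\cdots$. Put
\[ t_v(W)=\#\{l:\delta_l(W)\geq v\}\quad(1\leq v\leq m),\qquad \rho(W)=\sum_{v=1}^mt_v(W)=\lim_l\rho_l(W). \]
Thus $M\geq t_1\geq\cdots\geq t_m$, and $t_m\geq T$ if and only if $\rho_T=mT$.

For large $l$ the row space of $J_l$ is stable under Frobenius, so its reduced echelon form has entries in $\fq$. It follows that the $f\in S$ that are singular along $W$ form a subspace of codimension $\rho(W)$. The same reasoning for a single row gives Moore's lemma: if the entries of a row span an $\fq$-space of dimension $h$, then its first $l$ twists have rank $\min(l,h)$.

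\begin{lemma}\label{lemma.nakayama}
Let $f\in S$, and let $Z$ be an irreducible component of $\Sing f$. Let $W\supseteq Z$ be irreducible, with $v=\dim W-\dim Z\geq1$. If $\rho_l(W)=\rho_l(Z)$, then $l\leq t_v(Z)$.
\end{lemma}
\begin{proof}
We may assume $l\geq1$. Let $\mathcal{O}$ be the local ring of $W$ at the generic point of $Z$. The matrix $J_l$ has the same rank over the residue field and the fraction field of $\mathcal{O}$. By Cramer's rule, rows that span the row space over the residue field therefore generate the row module over $\mathcal{O}$. So this module is generated by the rows of $J_{l-1}^{(q)}$ and $\delta_l(Z)$ further rows.

Now pair the rows with the coefficient vector of $f$, whose entries lie in $\fq$. We find that the ideal $I=(f,\partial_2f,\ldots,\partial_mf)\mathcal{O}$ is generated by $\delta_l(Z)$ elements modulo $I^q$. By Nakayama's lemma, it is generated by $\delta_l(Z)$ elements. Its radical is the maximal ideal, so Krull's height theorem gives $\delta_l(Z)\geq v$.
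\end{proof}

\begin{lemma}\label{lemma.bezout}
Let $T\geq1$ and $1\leq w\leq m$ be integers. Suppose that $t_m(W)\geq T$ for every irreducible $W$ of dimension at least $w$, which is no condition if $w=m$. Then the proportion of $f\in S$ such that $\Sing f$ has a component $Z$ with $t_w(Z)\geq T$ is at most
\[ m\,\big(4dm(M+1)\big)^m q^{-T}. \]
\end{lemma}
\begin{proof}
Let $Z$ be such a component. We descend from $W=\Aff^{m-1}$ to $Z$ one dimension at a time. Suppose $W\supseteq Z$ is irreducible with $v=\dim W-\dim Z\geq1$. Since $f$ is singular along $Z$ but not along $W$, we have $\rho(W)>\rho(Z)$. Let $l=l_v\geq0$ be the least integer with $\rho_{l+1}(W)>\rho_{l+1}(Z)$. Choose a minor of $J_{l+1}$ of size $\rho_{l+1}(W)$ that is nonzero on $W$, in a way that depends only on $W$ and $l$. It vanishes on $Z$ and has degree at most
\[ dm(1+q+\cdots+q^l)\leq2dmq^l. \]
Replace $W$ by a component containing $Z$ of the zero set of this minor in $W$.

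Write $t_v=t_v(Z)$. By Lemma \ref{lemma.nakayama}, $l_v\leq t_v$. If $t_m\geq T$, put $b_v=t_v$ for $1\leq v<m$. If $t_m<T$, then the hypothesis shows that $l_v=t_m$ for $v\geq w$. In that case put $b_v=t_v$ for $v<w$ and $b_v=t_{v+1}$ for $w\leq v<m$. In both cases
\[ l_v\leq b_v\qquad\text{and}\qquad\sum_{v<m}b_v\leq\rho(Z)-T. \]
By B\'ezout's theorem, the number of such $Z$ with given dimension and given $(t_v)$ is at most
\[ \prod_{v<m}\ \sum_{l\leq b_v}2dmq^l\leq(4dm)^mq^{\rho(Z)-T}. \]
Each one lies in $\Sing f$ for a proportion $q^{-\rho(Z)}$ of $S$. There are at most $m(M+1)^m$ choices for the dimension and $(t_v)$.
\end{proof}

\subsection{Common zeroes of random polynomials}\label{ss.cutting}
The next lemma is a form of the induction on dimension used in \cite[Lemma 2.6]{Poonen}.

\begin{lemma}\label{lemma.cutting}
Let $W$ be an irreducible affine (resp. projective) variety of dimension at most $w$, and let $\cX\subseteq W(\fqbar)$. Let $g_1,\ldots,g_\ell$ be random polynomials (resp. forms) over $\fq$ of degree at most $d$. Suppose that there are numbers $0\leq a_i\leq a$ with
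\[ \Prob\big(g_i(x)=0\mid g_1,\ldots,g_{i-1}\big)\leq q^{-a_i}\quad\text{for all }x\in\cX. \]
Then the $g_i$ have a common zero in $\cX$ with probability at most
\[ \deg W\cdot(1+\ell d)^w\,q^{wa-\sum a_i}. \]
\end{lemma}
\begin{proof}
We induct on $\ell$, the case $\ell=0$ being trivial. We may assume $\cX\neq\emptyset$, so $g_1$ vanishes on $W$ with probability at most $q^{-a_1}$. Otherwise its zero set in $W$ is a union of varieties of dimension at most $w-1$ and total degree at most $d\deg W$. Apply the inductive hypothesis in each case and add the two bounds, using $a_1\leq a$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.tail}}\label{ss.tail-proof}
Suppose first that $d\geq m^5$, so that $d\to\infty$. By (F1), the closed points of degree $k$ with $\kappa<k\leq d/2$ contribute at most $\sum_{k>\kappa}2q^{(m-1)k}q^{-mk}=O(2^{-\kappa})$. For the other points, work in one of the $m$ standard charts, and let $S$ consist of all polynomials of degree at most $d$. By (F1) applied to its conjugates, a point of degree greater than $d/2$ has $t_m\geq\lfloor d/2\rfloor$. So does every irreducible variety through it. Lemma \ref{lemma.bezout} with $w=m$ and $M\leq(d+1)^m$ bounds the contribution by $q^{O(m^2\log d)-d/2}=o(1)$.

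From now on $d<m^5$, so that $m\to\infty$. We assume that $m$ is large and put
\[ s=\lfloor m/10\rfloor,\qquad H=m^{6/5}. \]
Given $x\in\PP^{m-1}(\fqbar)$, scale a nonzero coordinate to $1$. Let $K$ be the field generated by the coordinates, and let $U\subseteq K$ be their $\fq$-span. The numbers
\[ k=\dim K,\qquad r=\dim U,\qquad h=\dim U^2 \]
do not depend on the scaling. The conjugates of $x$ span a subspace $\Lambda$ of dimension $r$ defined over $\fq$. Note that $U^2$ is a subalgebra if and only if $h=k$. We divide the points into five classes. For the last three we work in the chart $x_1=1$ and write $f=F(1,x_2,\ldots,x_m)$. The bounds there will be $o(1/m)$, so they can be summed over the charts.

\subsubsection{Points with $r\leq s$ and $h=k$}
There are at most $4q^{r(m-r)}$ subspaces $\Lambda$, and $\PP(\Lambda)$ has at most $2q^{(r-1)k}$ points of degree $k$. In (F3), each $F_a(x)$ with $a\geq1$ is uniform on $U^{d-1}=K$. Since $r$ of the conjugates of $x$ are linearly independent, (F2) shows that $F_0$ is singular at $x$ with probability at most $q^{-r^2}$. The contribution of a pair $(k,r)$ is therefore at most
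\[ 8q^{r(m-r)+(r-1)k-(m-r)k-r^2}=8q^{-k-(k-r)(m-2r)}. \]
The sum over $k>\kappa$ and $r\leq\min(k,s)$ is $O(2^{-\kappa})$.

\subsubsection{Points with $r\leq s$ and $h<k$}
Here $r\geq2$, and Lemma \ref{lemma.kneser} with $A=U$ gives $h\geq3r/2$. Apply Lemma \ref{lemma.cutting} to $F_1,\ldots,F_{m-r}$ on $\PP(\Lambda)$, with $w=r$ and $a_i=a=3r/2$. The contribution of a given $r$ is at most
\[ q^{rm}(1+md)^rq^{-3r(m-2r)/2}\leq\big((1+md)q^{-m/5}\big)^r. \]
The sum over $r$ is $o(1)$.

\subsubsection{Points with $r>s$ and $k\leq H$}
Let $S$ be the space of polynomials of degree at most $3$. Then $f$ is singular at $x$ with probability at most $q^{-\rho(x)}$. By duality, $q^{mk-\rho(x)}-1$ is the number of nonzero $\lambda\in K^m$ such that
\begin{equation}\label{eq.relation}
\Tr_{K/\fq}\Big(\lambda_1g(x)+\sum_{j\geq2}\lambda_j\partial_jg(x)\Big)=0\quad\text{for all }g\in S.
\end{equation}
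Put
\[ R=K[\epsilon]/(\epsilon^2),\quad\varphi(a+b\epsilon)=\Tr_{K/\fq}(\lambda_1a+b),\quad u_1=1,\quad u_j=x_j+\lambda_j\epsilon\ \ (j\geq2). \]
The pairing defined by $\varphi$ is nondegenerate, and \eqref{eq.relation} is condition (2) of Proposition \ref{prop.isotropic}. Since $r>s$, condition (1) holds after one of at most $2^m$ reorderings of the coordinates.

Condition (3) also holds. A Lagrangian subalgebra containing the $u_j$ has dimension $k$ and surjects onto $K$. It is thus a field of order $q^k$, so it is the constant copy of $K$ in $R$. This forces $\lambda_j=0$ for $j\geq2$, and $\varphi(K)=0$ forces $\lambda_1=0$.

Summing over the $q^k$ values of $\lambda_1$, we obtain
\begin{equation}\label{eq.defect}
\sum_x\big(q^{mk-\rho(x)}-1\big)\leq q^{mk-sm/8+O(H^{3/2})}\leq q^{mk-m^2/100},
\end{equation}
where $x$ runs over the points of degree $k$ with $r>s$. Hence $\sum_xq^{-\rho(x)}\leq q^{-k}+q^{-m^2/100}$. The sum over $s<k\leq H$ is $o(1/m)$.

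We record a consequence. Take $k=\lfloor H\rfloor$. Among the $q^{(m-1)k}$ points of $\Aff^{m-1}(\mathbb{F}_{q^k})$, at most $kq^{(m-1)k/2}$ have smaller degree, and at most $q^{s(m+k)}$ have $r\leq s$. By \eqref{eq.defect}, some remaining point has $\rho(x)=mk$. As $J^{(q^k)}(x)=J(x)$, it has $\rho_k(x)=mk$. Thus, for all large $m$ and all $q$,
\begin{equation}\label{eq.generic}
t_m(\Aff^{m-1})\geq\lfloor m^{6/5}\rfloor\quad\text{for the polynomials of degree at most }3.
\end{equation}

\subsubsection{Points with $r>s$ and $h\leq H<k$}
Write $x=(u_1,\ldots,u_m)$ with $u_1=1$. Let $U_j$ be the span of $u_1,\ldots,u_j$, and put $h_j=\dim U_j^2$ and $\sigma=\lceil\sqrt H\rceil$. We order the coordinates as follows.
\begin{itemize}
\item Begin with $\sigma$ linearly independent coordinates, the first being $u_1$.
\item Add at most $\log_2H+1$ more, until the field generated has degree greater than $H$.
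\item As long as possible, add a coordinate that increases $h_j$ by at least $\sigma$. Let $j_0\leq3\sigma$ be the number of coordinates listed when this stops.
\item List the rest so that $\dim U_{2s}\geq s$.
\end{itemize}
There are $q^{O(H)}$ possibilities for the ordering, $j_0$ and $(h_j)$. Fix these data, and let $\cX$ be the corresponding set of points.

For $j>j_0$, define $c_j$ in one of two ways.
\begin{enumerate}
\item[(a)] If $j>2s$ and $h_j=h_{j-1}$, put $c_j=h_j-s/2$. Here $u_j$ lies in
\[ B_{j-1}=\{b\in K:bU_{j-1}\subseteq U_{j-1}^2\}\subseteq U_{j-1}^2. \]
The space $U_{j-1}^2$ is not a subalgebra, since it generates a field of degree greater than $H$. So $\dim B_{j-1}\leq c_j$ by Lemma \ref{lemma.kneser}.
\item[(b)] Otherwise put $c_j=h_{j_0}+\sigma$. By Lemma \ref{lemma.ratio} and the choice of $j_0$, we have $au_j=b$ for some nonzero $a\in U_\sigma$ and some $b\in U_{j_0}^2$.
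\end{enumerate}
We always have $c_j\leq h_j+\sigma$. We have $c_j\leq h_j-s/2$ for all $j>2s$ with at most $s/2+\sigma$ exceptions, because $h_j$ increases at each such $j$ of type (b). Hence
\begin{equation}\label{eq.saving}
\sum_{j>j_0}c_j\leq\sum_{j\leq m}h_j-m^2/30.
\end{equation}

We claim that $\cX$ is covered by irreducible varieties of dimension at most $j_0$ and total degree at most $q^{\sum c_j+O(H^{3/2})}$. Given $x\in\cX$, we construct a sequence of pairs $(j,W)$, where $W\subseteq\Aff^{j-1}$ is irreducible and contains $x'=(u_2,\ldots,u_j)$. We start from $(j_0,\Aff^{j_0-1})$ and stop when $j=m$. Let $\widetilde U_i$ be the $\fq$-span of the functions $1,x_2,\ldots,x_i$ on $W$. Evaluation at $x'$ maps $\widetilde U_j^2$ onto $U_j^2$. There are two kinds of step.

\emph{Cutting.} If $\dim\widetilde U_j^2>h_j$, then any fixed subspace of $\widetilde U_j^2$ of dimension $h_j+1$ contains a nonzero function that vanishes at $x'$. If $\dim\widetilde U_j^2=h_j$, look instead for a nonzero function $ab-c$ that vanishes at $x'$, with $a\in\widetilde U_j$ and $b,c\in\widetilde U_j^2$. In either case the function comes from a list of size at most $q^{3H}$ that depends only on $W$. Replace $W$ by a component through $x'$ of its zero set.

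\emph{Extending.} If no cut is available, then evaluation identifies $\widetilde U_j^2$ with $U_j^2$. It also identifies $\{b\in\widetilde U_j^2:b\widetilde U_j\subseteq\widetilde U_j^2\}$ with $B_j$. By (a) and (b), the point $(x',u_{j+1})$ then satisfies an equation $ax_{j+1}=b$, with $0\neq a\in\widetilde U_j$ and $b\in\widetilde U_j^2$, from a list of size at most $q^{c_{j+1}}$ that depends only on $W$. Replace $W$ by a component through this point of the zero set in $W\times\Aff^1$, and replace $j$ by $j+1$.

Cutting lowers the dimension and extending preserves it. So there are at most $j_0$ cuts and at most $m$ steps, which can be interleaved in $2^{O(m)}$ ways. All the equations have degree at most $3$. By B\'ezout's theorem, each step multiplies the total degree of the possible $W$ by at most three times the size of the list. Since $j_0H=O(H^{3/2})$, the claim follows.

For $Q$ of degree at most $2$ in $x_2,\ldots,x_{j-1}$, we have
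\begin{equation}\label{eq.triangular}
\partial_j(x_jQ)=Q\qquad\text{and}\qquad\partial_i(x_jQ)=0\quad(i>j).
\end{equation}
So, given $\partial_mf,\ldots,\partial_{j+1}f$, the polynomial $\partial_jf$ vanishes at a point of $\cX$ with probability at most $q^{-h_{j-1}}$. Apply Lemma \ref{lemma.cutting} to $\partial_mf,\ldots,\partial_2f$ on each variety of the covering, with $w=j_0$ and $a=H$. By \eqref{eq.saving}, the total contribution of this class is at most $q^{-m^2/30+O(H^{3/2})}=o(1/m)$.

\subsubsection{Points with $h>H$}
Condition on the part $f_0$ of $f$ of degree greater than $3$. Let $S$ be spanned by $f_0$ and the polynomials of degree at most $3$. Then $M\leq m^3$, and $f$ is uniform on a subset of $S$ of density at least $1/q$. We apply Lemma \ref{lemma.bezout} with
\[ w=\lceil m/4\rceil,\qquad T=\lfloor H/100\rfloor. \]

First we check its hypothesis. Let $\dim W\geq w$. After reordering, $x_2,\ldots,x_{w+1}$ are algebraically independent on $W$. Consider the columns of $J_T$ given by polynomials of degree at most $3$ in these variables. They vanish in the rows belonging to $\partial_j$ for $j>w+1$. They have rank $(w+1)T$, by \eqref{eq.generic} with $w+1$ in place of $m$. For each $j>w+1$, consider also the columns $x_jQ$, where $Q$ has degree at most $2$ in $x_2,\ldots,x_{w+1}$. They vanish in the rows of $\partial_i$ for $i>w+1$, $i\neq j$. They have rank $T$ in the rows of $\partial_j$ by Moore's lemma, since $\binom{w+2}{2}\geq T$. Hence $\rho_T(W)=mT$.

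Next let $Z$ be a component of $\Sing f$ through a point $x$ with $h>H$. We show that $t_w(Z)\geq T$. Split $x_2,\ldots,x_m$ into five groups of nearly equal size. Then $U^2$ is the sum of ten spaces $V^2$, where $V$ is spanned by $1$ and two of the groups. So after reordering, we have $h_j\geq H/10\geq10T$ for all $j\geq m/2$. By \eqref{eq.triangular} and Moore's lemma,
\[ \rho_{10T}(Z)\geq\rho_{10T}(x)\geq\sum_{j=2}^m\min(10T,h_{j-1})\geq10T(m/2-1). \]
If $t_w(Z)<T$, then $\rho_{10T}(Z)\leq mT+9T(w-1)\leq\frac{13}{4}mT$, a contradiction.

The contribution of this class is therefore at most $q^{O(m\log m)-T}=o(1/m)$. This completes the proof of Proposition \ref{prop.tail}. \qed

\section{Moments of traces}\label{s.moments}

In this section we prove Theorem \ref{main.traces}. We compute the moments conditionally on singularities at finitely many points (Proposition \ref{prop.conditional}), and then remove the singular forms by inclusion--exclusion and Proposition \ref{prop.tail}.

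Until the last paragraph of the section, limits are along a sequence with $n+d\to\infty$ and $q^n\to\infty$. By passing to subsequences, we may assume either that $n\to\infty$, or that $n$ is constant and $d\to\infty$.

\subsection{The independent model}
For an arbitrary form $F$, let $\tau_k$ be the right-hand side of \eqref{eq.trace} for the zero set of $F$. For a closed point $P$ of $\PP^{n+1}$, put
\[ \xi_P=\mathbf{1}_{F(P)=0}-q^{-\deg P},\qquad\text{and let}\qquad Y_k=kq^{-nk/2}\sum_{\deg P=k}\xi_P. \]
Let $\pi_k$ be the number of closed points of degree $k$. Since $\sum_{e\mid k}e\pi_e=q^k\#\PP^n(\mathbb{F}_{q^k})+1$, we have
\begin{equation}\label{eq.decomposition}
\tau_k=\sum_{e\mid k}q^{-n(k-e)/2}Y_e+\mu_k,\qquad
\mu_k=q^{-nk/2}\Big(q^{-k}+\sum_{e\mid k,\ e<k}e\pi_e(q^{-e}-q^{-k})\Big).
\end{equation}
We always have $e\pi_e\leq2q^{(n+1)e}$, so $\mu_k$ is bounded by an absolute constant. For fixed $e$,
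\[ e\pi_e=(1+o(1))\frac{q^{(n+1)e}}{1-q^{-e}}. \]
So for fixed $k$, the term $e=k/2$ of $\mu_k$ tends to $1$ and the other terms tend to $0$. That is, $\mu_k\to\eta_k$.

Let $\xi'_P$ be independent random variables, where $\xi'_P+q^{-\deg P}$ is Bernoulli with mean $q^{-\deg P}$. Define $Y'_k$ from them as above. It is a sum of independent centred terms bounded by $kq^{-nk/2}=o(1)$, and its variance is
\[ k^2\pi_kq^{-(n+1)k}(1-q^{-k})\longrightarrow k. \]
Its higher cumulants therefore tend to $0$. Hence the joint moments of the $Y'_k$ converge to those of the $\sqrt k\gamma_k$.

\subsection{Dependent configurations}
We will use the following observation. Let $\Gamma$ be a finite set of geometric points whose span has vector space dimension $r$. Dividing by a linear form that vanishes nowhere on $\Gamma$, the linear forms give an $r$-dimensional space $U$ of $\fqbar$-valued functions on $\Gamma$. It contains $1$ and separates points. If $U^2=U$, then $U$ is an algebra, so it contains every function. Thus
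\begin{equation}\label{eq.growth}
r<\#\Gamma\quad\Longrightarrow\quad\dim U^2\geq r+1.
\end{equation}

Let $\Sigma$ be a finite set of geometric points, and let $x_1,\ldots,x_k$ be a list of geometric points, with repetitions allowed. Call $x_i$ \emph{free} if some form of degree $d$ over $\fqbar$ is singular along $\Sigma$, is nonzero at $x_i$, and vanishes at every $x_j\neq x_i$.

\begin{lemma}\label{lemma.free}
Suppose that every free point occurs at least twice in the list, and that some point of the list is not free. Then the span of the list, modulo the span of $\Sigma$, has dimension less than $k/2$.
\end{lemma}
\begin{proof}
Project from the span of $\Sigma$, and let $\Gamma$ be the set of images of those $x_i$ that lie outside this span. Let $\Gamma'\subseteq\Gamma$ consist of the points that occur in some linear relation among the evaluations on forms of degree $d$ on the quotient. A generic relation involves all of $\Gamma'$. If $U$ is the space attached to $\Gamma'$ as above, this relation gives a nondegenerate pairing on functions on $\Gamma'$ for which $U$ is orthogonal to $U^2$. So $\dim U+\dim U^2\leq\#\Gamma'$. By \eqref{eq.growth}, the span of $\Gamma'$ has dimension less than $\#\Gamma'/2$, unless $\Gamma'$ is empty.

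Forms of degree $d$ on the quotient are singular along the span of $\Sigma$. So if only one entry of the list lay above a point of $\Gamma\setminus\Gamma'$, it would be free and not repeated. Hence at least two entries lie above each such point.

The dimension in question is thus at most $k/2$. If it equals $k/2$, then no $x_i$ lies in the span of $\Sigma$, the set $\Gamma$ is linearly independent, and exactly two entries lie above each of its points. Given $x_i$, choose a linear form $y$ on the quotient that vanishes at every point of $\Gamma$ except the image of $x_i$. Choose a linear form $y'$ that is nonzero at $x_i$ and that vanishes at the other entry with the same image, if that entry is a different point. The form $y^{d-1}y'$ shows that $x_i$ is free. So every point is free, a contradiction.
\end{proof}

\begin{proposition}\label{prop.conditional}
Fix a polynomial $\Phi$ in finitely many variables and an integer $b\geq0$. Uniformly over sets $\Sigma$ of closed points of total degree at most $b$,
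\[ \E\big[\Phi(\tau_1,\tau_2,\ldots)\mid F\text{ is singular along }\Sigma\big]\longrightarrow\E\big[\Phi(\gamma_1+\eta_1,\sqrt2\gamma_2+\eta_2,\ldots)\big]. \]
\end{proposition}
\begin{proof}
By \eqref{eq.decomposition}, it suffices to show that the conditional expectation of a monomial $Y_{k_1}\cdots Y_{k_j}$ is $\E[Y'_{k_1}\cdots Y'_{k_j}]+o(1)$.

Suppose that $n$ is constant and $d\to\infty$. By (F1), for large $d$ any $j$ of the relevant $\xi_P$ with $P\notin\Sigma$ have, conditionally, the same joint law as the $\xi'_P$. The points of $\Sigma$ contribute $O(q^{-n/2})=o(1)$ to each $Y_{k_i}$ and $Y'_{k_i}$. This proves the claim in this case.

Suppose that $n\to\infty$, and put $k=\sum k_i$. Expand both expectations as sums over tuples $(P_1,\ldots,P_j)$ with $\deg P_i=k_i$. The conjugates of the $P_i$ form a list of $k$ geometric points, and freeness is invariant under conjugation. If $P_i$ is free, then the forms over $\fq$ that are singular along $\Sigma$ and vanish at the other closed points of the tuple take every value at $P_i$. So, conditionally, $F(P_i)$ is uniform and independent of the values at those other points.

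If all the $P_i$ are free, then the two terms for this tuple agree. If some free $P_i$ is not repeated, then both vanish. Every other tuple satisfies the hypotheses of Lemma \ref{lemma.free}. It therefore lies in a subspace spanned by $\Sigma$ and $\lfloor(k-1)/2\rfloor$ vectors of $\fq^m$. There are at most $q^{m(k-1)/2}$ such subspaces, and each contains at most $q^{(k+b)k}$ tuples. Since $|\xi_P|,|\xi'_P|\leq1$, these tuples contribute
\[ O\big(q^{-nk/2+(n+2)(k-1)/2+(k+b)k}\big)=O\big(q^{-n/2+O(1)}\big)=o(1).\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{main.traces}}
Fix $\kappa$, and let $\nu$ be the number of closed points of degree at most $\kappa$ at which $F$ is singular.

\begin{lemma}\label{lemma.factorial}
For fixed $j$, we have $\E\binom{\nu}{j}=\sum_\Sigma q^{-m\deg\Sigma}+o(1)$, where $\Sigma$ runs over the sets of $j$ closed points of degree at most $\kappa$. This sum is at most $2^j/j!$.
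\end{lemma}
\begin{proof}
The left-hand side is the sum over $\Sigma$ of the probability that $F$ is singular along $\Sigma$. If $d\to\infty$, this probability is eventually $q^{-m\deg\Sigma}$ for all $\Sigma$, by (F1).

Suppose $n\to\infty$. Let $\Sigma$ have total degree $k$ and span a subspace of dimension $r$. If $r=k$, the probability is $q^{-mk}$ by (F2). If $r<k$, then it is at most $q^{-(m-r)(r+1)}$ by (F3) and \eqref{eq.growth}, and so is $q^{-mk}$. There are at most $q^{mr+O(1)}$ sets $\Sigma$ with a given $r$. So the sets with $r<k$ contribute $q^{-m+O(1)}$ to each side.

The last assertion follows from $\sum_Pq^{-m\deg P}\leq\sum_{k\geq1}2q^{-k}\leq2$.
\end{proof}

The Bonferroni inequalities give, for every $j$,
\begin{equation}\label{eq.bonferroni}
\Big|\mathbf{1}_{\nu=0}-\sum_{i<j}(-1)^i\binom{\nu}{i}\Big|\leq\binom{\nu}{j}.
\end{equation}
Take expectations, pass to the limit, and then let $j\to\infty$. By Lemma \ref{lemma.factorial},
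\[ \Prob(\nu=0)=\prod_{\deg P\leq\kappa}(1-q^{-m\deg P})+o(1). \]
The product is at least $\zeta_{\PP^{m-1}}(m)^{-1}\geq\prod_{i\geq1}(1-2^{-i})>0.28$. Taking $\kappa$ large in Proposition \ref{prop.tail}, we find that eventually
\begin{equation}\label{eq.smooth}
\Prob(F\text{ is smooth})\geq1/4.
\end{equation}

Now let $\Phi=\Phi(\tau_1,\tau_2,\ldots)$ be a real polynomial for which the Gaussian expectation in Proposition \ref{prop.conditional} is zero. Summing that proposition over $\Sigma$ gives $\E[\Phi\binom{\nu}{i}]\to0$ for each $i$. Applying it to $1+\Phi^2$ gives
\[ \limsup\E\Big[|\Phi|\binom{\nu}{j}\Big]\leq C_\Phi\frac{2^j}{j!}. \]
By \eqref{eq.bonferroni}, $\E[\Phi\mathbf{1}_{\nu=0}]\to0$. By the Cauchy--Schwarz inequality and Proposition \ref{prop.tail},
\[ \big|\E[\Phi\mathbf{1}_{F\text{ smooth}}]-\E[\Phi\mathbf{1}_{\nu=0}]\big|^2\leq\E[\Phi^2]\big(O(2^{-\kappa})+o(1)\big). \]
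Here $\E[\Phi^2]$ is bounded, by Proposition \ref{prop.conditional} with $\Sigma=\emptyset$. Since $\kappa$ is arbitrary, \eqref{eq.smooth} shows that the average of $\Phi$ over the smooth forms tends to $0$. By \eqref{eq.trace}, this proves that (1) implies (2).

Conversely, suppose that (1) fails. Then $q$ and $n$ are constant along a subsequence, and there $\Tr\Theta$ takes values in the fixed discrete set $q^{-n/2}\mathbb{Z}$. So it cannot converge in law to a Gaussian. A Gaussian is determined by its moments, so (2) fails. \qed

\section{The distribution of the $L$-function}\label{s.L}

In this section we prove Theorem \ref{main.L}. The additional input is a second moment bound for traces of high powers, which we deduce from Proposition \ref{prop.isotropic} for the algebra $K\times K$.

\subsection{Traces of high powers}
\begin{proposition}\label{prop.variance}
There are absolute constants $C$ and $k_0$ such that $\E[\tau_k^2]\leq Ck^2$ in each of the following cases:
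\begin{enumerate}
\item $k\leq d/2$;
\item $m\geq k_0$ and $k_0\leq k\leq m^{5/4}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (1), any two closed points of degree at most $k$ have total degree at most $d$, so the values of $F$ at them are uniform and independent. Hence $\E[Y_e^2]\leq2e$ for $e\leq k$, and \eqref{eq.decomposition} gives the bound.

In case (2) we may thus assume $d<2k$. Let $K=\mathbb{F}_{q^k}$, and let $\psi$ be a nontrivial additive character of $\fq$. Counting the zeroes of $F$ in $K^m$ by orthogonality shows that $\tau_k$ is the average over $\lambda\in K^\times$ of
\[ g_\lambda=q^{-mk/2}\sum_{x\in K^m}\psi\big(\Tr_{K/\fq}\lambda F(x)\big). \]
So it suffices to bound $\E|g_\lambda|^2$ for each $\lambda$.

Put $s=\lfloor\min(k,m)/10\rfloor$. If $k_0$ is large, then $s\geq\sqrt{2k}$. Moreover, at most $q^{(s+1)(m+k)}\leq q^{mk/2}$ vectors $x$ have coordinates that span an $\fq$-space of dimension at most $s+1$. Omitting them changes $g_\lambda$ by at most $1$. Let $g'_\lambda$ be the resulting sum.

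Put $R=K\times K$ and $\varphi(a,b)=\Tr_{K/\fq}\lambda(a-b)$. View a pair $(x,y)$ of vectors as a tuple $u\in R^m$, with span $U$. As $F$ varies, $F(u)$ is uniform on $U^d$. Hence $q^{mk}\E|g'_\lambda|^2$ is the number of $u=(x,y)$ such that $\varphi(U^d)=0$ and the coordinates of each of $x$ and $y$ span a space of dimension at least $s+2$.

Call such a tuple \emph{special} if $U\subseteq cR'$, where $c$ is a unit and $R'$ is a subalgebra of dimension $k$ with $\varphi(c^dR')=0$. There are two kinds of subalgebra of dimension $k$.
\begin{itemize}
\item $R'$ is the graph of one of the $k$ automorphisms $\theta$ of $K/\fq$. We may take $c=(1,\zeta)$, and the condition becomes $\zeta^d=\theta(\lambda)/\lambda$. This gives at most $dk$ spaces $cR'$.
\item $R'=K_0\times K_0$, where $[K:K_0]=2$. The kernel of $\Tr_{K/K_0}$ is a $K_0$-line. So the condition determines the $d$th power of each component of $c$ in the cyclic group $K^\times/K_0^\times$. This gives at most $d^2$ spaces $cR'$.
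\end{itemize}
There are therefore at most $(dk+d^2)q^{mk}\leq6k^2q^{mk}$ special tuples.

The set of remaining tuples is stable under $\mathrm{GL}_m(\fq)$. After applying a uniformly random element of this group, the first $s$ coordinates of $x$ are linearly dependent with probability at most $q^sq^{-(s+2)}\leq1/4$. The same holds for $y$. So for at least half of the remaining tuples, $u_1,\ldots,u_s$ is a basis of a regular subspace. For these, the tuple $(u_j/u_1)_j$ satisfies the three conditions of Proposition \ref{prop.isotropic} for the linear form $a\mapsto\varphi(u_1^da)$. Summing over $u_1$, the number of remaining tuples is at most
\[ 2q^{2k}\,q^{mk-sm/8+O(k^{3/2}+m)}. \]
In the range (2), this is at most $q^{mk}$ once $k_0$ is large. Hence $\E|g'_\lambda|^2\leq6k^2+1$.
\end{proof}

\subsection{Proof of Theorem \ref{main.L}}
Expectations are now over the smooth forms. For $|z|<1$,
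\[ \log L(z)=-\sum_{k\geq1}\frac{\Tr\Theta^k}{k}z^k. \]
By Theorem \ref{main.traces}, each partial sum converges in law to the corresponding partial sum of
\begin{equation}\label{eq.limit}
-(-1)^n\sum_{k\geq1}\frac{\sqrt k\gamma_k+\eta_k}{k}z^k=\frac{(-1)^n}{2}\log(1-z^2)-(-1)^n\sum_{k\geq1}\frac{\gamma_k}{\sqrt k}z^k.
\end{equation}
This series almost surely converges locally uniformly on the disc. It remains to show that the tails of $\log L$ are uniformly small.

Put $k_1=d/2$ if $d\geq m^5$, and $k_1=m^{5/4}$ otherwise. Since $N\leq d^m$, we have $k_1/\log N\to\infty$. By Proposition \ref{prop.variance} and \eqref{eq.smooth}, eventually $\E|\Tr\Theta^k|=O(k)$ for $k_0\leq k\leq k_1$. For larger $k$ we use $|\Tr\Theta^k|\leq N$. Thus, for fixed $r<1$ and $\kappa\geq k_0$,
\[ \E\Big[\sup_{|z|\leq r}\Big|\sum_{k>\kappa}\frac{\Tr\Theta^k}{k}z^k\Big|\Big]\leq\frac{O(r^\kappa)+Nr^{k_1}}{1-r}=\frac{O(r^\kappa)}{1-r}+o(1). \]
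Letting $\kappa\to\infty$, we conclude that $\log L$ converges in law to \eqref{eq.limit} for the topology of locally uniform convergence. The exponential is continuous for this topology, and the $\gamma_k$ are symmetric, so the theorem follows. \qed

\end{document}
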